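# Critical dynamical fluctuations of the Ising model above four dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the nearest-neighbour Ising model on $\mathbb Z^d$, $d\ge5$, under Glauber dynamics or a reversible superposition of Glauber and Kawasaki dynamics. We prove that the stationary spin field at the critical temperature converges, under diffusive scaling, to the solution of the stochastic heat equation. In the near-critical window the equation acquires a mass. The kinetic coefficient is positive, is given by a Green–Kubo formula, and determines the exact asymptotics of the relaxation of the magnetisation. No small parameter is involved.

The proof rests on a new theorem of Lee–Yang type: for any finite ferromagnet, the first zero-free region of imaginary fields remains zero-free after adding an arbitrary real field, of any sign. Combined with stochastic localisation, it allows us to close the equation for the spin field.

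## 1 Introduction

This article describes the large-scale dynamics of a short-range spin system at its critical point. For a scalar order parameter with no conservation law, the expected description is Model A of Hohenberg and Halperin [HH]. Above four dimensions it predicts that the spin field is the only slow observable and that it solves a linear stochastic heat equation. The microscopic rates should survive only through one positive constant, the kinetic coefficient.

Rigorous derivations of critical equations have relied on some mechanism that averages the interaction. For mean-field models [Da] and Kac models [MW, GMW], this is the long range of the potential. Dagallier and Landim [DL] treat short-range spin flips in dimension one, superposed with fast infinite-temperature stirring. The stirring leaves a single slow mode, which converges to a cubic diffusion; see [CLT] for the stationary state. They point to two problems beyond their method: systems with a diverging number of slow modes, and the critical dynamics of the Ising model itself.

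For the nearest-neighbour model, the static theory in $d\ge5$ includes Gaussianity of scaling limits [A, F] and up-to-constant bounds on the two-point function [DP]. Exact two-point asymptotics were obtained for large $d$ in [S]. On the dynamical side, polynomial bounds on relaxation were proved in [LS] for $d=2$ and in [BD] for $d\ge5$; see also [Hu]. These bounds do not identify the time-scale. We know of no earlier space-time scaling limit for the critical dynamics on $\mathbb Z^d$.

Here we establish the Model A prediction in every dimension $d\ge5$. Theorem 2.1 gives the scaling limit of the spin field, at and near $\beta_c$. Theorem 2.2 shows that the magnetisation relaxes as a pure exponential, with rate asymptotic to a constant divided by the susceptibility.

The difficulty is that the drift of a spin is a nonlinear local function, and no fast dynamics is available to average it. We separate scales by observing the configuration through Gaussian noise. Conditionally on the observation, the spins form an Ising model at higher temperature in a random field of mixed signs. We then need this conditional measure to be nearly Gaussian on large scales, whereas the usual random current bounds require a field of constant sign. Theorem 2.3, a zero-freeness result valid on every finite graph, supplies the missing estimate.

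Section 2 presents the model and results. Section 3 proves Theorem 2.3, and Section 4 derives the localisation estimates. Section 5 closes the equation for the spin field, and Section 6 proves Theorems 2.1 and 2.2. The appendix identifies the limit of the static two-point function.

## 2 Model and results

### 2.1 The stochastic Ising model

Fix $d\ge5$. For $\beta\le\beta_c$, let $\mu_\beta$ be the zero-field nearest-neighbour Ising measure on $\{-1,1\}^{\mathbb Z^d}$. It is the unique Gibbs measure, including at $\beta_c$ [ADS]. Set
$$G_\beta(x)=\mu_\beta(\sigma_0\sigma_x),\qquad \chi(\beta)=\sum_xG_\beta(x),\qquad S_\beta(p)=\sum_xe^{ip\cdot x}G_\beta(x),$$
the last for $\beta<\beta_c$. We write $\sigma(f)=\sum_xf(x)\sigma_x$.

Let $\mathcal A$ be a finite family of finite subsets of $\mathbb Z^d$, with $\{0\}\in\mathcal A$. Denote by $\sigma^A$ the configuration flipped on $A$, and by $\tau_x$ the translations. The generator is
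$$\mathcal LF=\sum_x\sum_{A\in\mathcal A}c_A(\tau_x\sigma)\,\partial_{x,A}F,\qquad \partial_{x,A}F=F(\sigma^{x+A})-F(\sigma).$$
The rates $c_A\ge0$ have a fixed finite range, are continuous in $\beta$, and satisfy detailed balance for $\mu_\beta$. We assume $c_{\{0\}}>0$. This covers heat-bath and Metropolis dynamics, with or without reversible Kawasaki exchanges.

Let $P_s$ be the semigroup, $\mathcal E$ the Dirichlet form and $\sigma(t)$ the stationary process. At $\beta=\beta_c$, define
$$R(s)=\sum_z\mathcal E(\sigma_0,P_s\sigma_z)=-\sum_z\frac{d}{ds}\mathbb E[\sigma_0(0)\sigma_z(s)],\qquad \Gamma=\lim_{s\to\infty}R(s).\tag{2.1}$$
The series converges by (2.7) below, and Lemma 5.1 shows that $R$ is non-increasing.

At criticality, the sum of the spins in a box of side $n$ has variance of order $n^{d+2}$. Its martingale part has variance of order $n^d$ per unit time. This suggests the time-scale $n^2$ and the field
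$$X^n_t(H)=n^{-(d+2)/2}\sum_xH(x/n)\,\sigma_x(n^2t),\qquad H\in C_c^\infty(\mathbb R^d).$$

### 2.2 Results

**Theorem 2.1.** *The constant $\Gamma$ belongs to $(0,\infty)$, and there is $D=D(d)>0$ such that the following holds. Let $\beta_n\le\beta_c$ satisfy $n^2/\chi(\beta_n)\to\theta\in[0,\infty)$; in particular one may take $\beta_n=\beta_c$ and $\theta=0$. Then $X^n$ converges to the stationary solution of*
$$\partial_tX=\Gamma(D\Delta-\theta)X+\sqrt{2\Gamma}\,\xi,\tag{2.2}$$
*where $\xi$ is space-time white noise. Precisely, for any finitely many test functions and any $T>0$, their joint law converges in the Skorokhod topology on $[0,T]$ to that of the centred Gaussian process with covariance*
$$\mathbb E[X_t(H)X_s(H')]=\int_{\mathbb R^d}\frac{\hat H(k)\overline{\hat H'(k)}}{\theta+D|k|^2}\,e^{-\Gamma(\theta+D|k|^2)|t-s|}\,\frac{dk}{(2\pi)^d}.\tag{2.3}$$

The same constant governs the magnetisation. For $\beta<\beta_c$, let $C_\beta(t)=\sum_x\mathbb E[\sigma_0(0)\sigma_x(t)]$.

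**Theorem 2.2.** *As $\beta\uparrow\beta_c$, with $\chi=\chi(\beta)$,*
$$\frac{C_\beta(\chi t)}{\chi}\longrightarrow e^{-\Gamma t}\quad(t\ge0),\qquad \int_0^\infty\frac{C_\beta(t)}{C_\beta(0)}\,dt\sim\frac{\chi}{\Gamma}.$$

### 2.3 Closing equations: a zero-free region

Let $\Lambda$ be a finite set with couplings $J_{xy}\ge0$. For $z\in\mathbb C^\Lambda$, define
$$Z_J(z)=\sum_\sigma\exp\Big(\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y+\sum_xz_x\sigma_x\Big),$$
$$\mathcal B_J=\{\psi\in[0,\infty)^\Lambda:\ Z_J(i\psi')\ne0\text{ for all }0\le\psi'\le\psi\}.$$
Inequalities and absolute values of vectors are understood entrywise.

**Theorem 2.3.** *If $\varphi\in\mathbb R^\Lambda$ and $|\varphi|\in\mathcal B_J$, then $Z_J(h+i\varphi)\ne0$ for every $h\in\mathbb R^\Lambda$.*

Ding, Song and Sun [DSS] proved that real fields can only decrease covariances. Theorem 2.3 is a complex counterpart of their result, and like theirs its proof is an induction on the number of vertices. For monotonicity of the first zero in the couplings, without a real field, see [CJN].

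Theorem 2.3 turns Aizenman's zero-field bound on the fourth cumulant into a bound on the third cumulant in every field. This controls the linearisation of stochastic localisation, from which we obtain a replacement estimate for the drift.

The localisation scheme [E, CE] is, in the form used here, the Polchinski flow of [BD]. Linearised flows of this kind appear in the study of transport maps [KM, MS]. Replacing a drift by a linear field plus a term in the range of the generator follows the idea of the non-gradient method [KL].

### 2.4 Known estimates

Constants $c,C$ depend only on $d$ and the rates, unless indicated. Put
$$\nabla_xF=\tfrac12\big(F|_{\sigma_x=1}-F|_{\sigma_x=-1}\big).$$
We use the FKG, Griffiths and Lebowitz inequalities, the Lee–Yang theorem [LY], and the following facts.

By [A, DP, FSS],
$$\chi(\beta)\asymp\frac1{\beta_c-\beta},\qquad G_\beta(x)\le\frac{Ce^{-c\sqrt{\beta_c-\beta}\,|x|}}{(1+|x|)^{d-2}},\qquad S_\beta(p)\le\frac C{|p|^2},\tag{2.4}$$
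the last for $\beta\ge\beta_c/2$ and $p\in[-\pi,\pi]^d$. On the torus of side $L\ge3$, the two-point function is at most $\sum_{j\in\mathbb Z^d}G_\beta(x+Lj)$ [LPS, Section 1.4].

For a finite ferromagnet in any real field, with zero-field two-point function $G$,
$$0\le\operatorname{Cov}(\sigma_x,\sigma_y)\le G(x,y),\tag{2.5}$$
$$|\operatorname{Cov}(F,F')|\le\sum_{x,y}\|\nabla_xF\|_\infty\|\nabla_yF'\|_\infty\,G(x,y).\tag{2.6}$$
The upper bound in (2.5) is [DSS, Corollary 1.3]. Inequality (2.6) follows from it and FKG, since $\sum_x\|\nabla_xF\|_\infty\sigma_x\pm F$ are increasing [N2].

Finally, finite speed of propagation [L, Section I.3] gives, uniformly in $\beta$ and the volume,
$$\|\nabla_xP_s\sigma_z\|_\infty\le C_se^{-|x-z|}.\tag{2.7}$$

### 2.5 Discussion and perspectives

**The kinetic coefficient.** A mean-field closure of the equation would give $R(0)$ in place of $\Gamma$. The difference $R(0)-\Gamma\ge0$ is the contribution of the fast observables.

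**Scope.** We treat stationary reversible dynamics. Dimension four is not covered: the integrability in Lemma 4.1 fails there, and logarithmic corrections are expected.

## 3 Zeros in an arbitrary real field

We prove Theorem 2.3 by induction on $k=|\Lambda|$. For $k=1$, it says that $\cosh(h+i\varphi)\ne0$ when $|\varphi|<\pi/2$. Assume from now on that it holds for all models with fewer than $k$ vertices.

For $A\subset\Lambda$, write $Z_A$ and $\mathcal B(A)$ for the objects with couplings restricted to $A$. Vectors are restricted without change of notation. Let $J_x=(J_{xy})_y$ and $m^A_y=\partial_{z_y}\log Z_A$. On a zero-free tube we use the logarithm that is real for real fields. The set $\mathcal B(A)$ is open in the orthant, is contained in $[0,\pi/2)^A$, and factorises over connected components.

### 3.1 The first zero-free region

For $x\in A$ and $\psi\in\mathcal B(A-x)$ with $\psi_x\ge0$, set
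$$\alpha^A_x(\psi)=\psi_x+\operatorname{Im}\log Z_{A-x}(J_x+i\psi).$$
Summing over $\sigma_x$ and using spin-flip symmetry gives, for real $a$,
$$Z_A(ae_x+i\psi)=2|Z_{A-x}(J_x+i\psi)|\cosh\big(a+i\alpha^A_x(\psi)\big).\tag{3.1}$$

**Lemma 3.1.** *Let $x\in A$ and $|A|\le k$.*

(a) *For $\psi\in\mathcal B(A-x)$, the angle $\alpha_x^A$ is non-decreasing in each $\psi_y$ and each $J_{xy}$. Moreover, $\psi\in\mathcal B(A)$ if and only if $\alpha^A_x(\psi)<\pi/2$.*

(b) *If $A$ is connected, $\psi$ has positive entries and $r\psi\in\mathcal B(A)$ for all $r<1$, then $\psi\in\mathcal B(A-x)$. Consequently, for every $A$, $\psi\in\mathcal B(A)$ implies $\psi\in\mathcal B(A-x)$.*

(c) *If $|A|<k$, $\psi\in\mathcal B(A)$ and $h$ is real, then $\operatorname{Im}m^A_x(h+i\psi)\ge0$, strictly if $\psi_x>0$.*

*Proof.* We use induction on $|A|$.

(a) For $y\ne x$, the derivatives of $\alpha_x^A$ in $J_{xy}$ and $\psi_y$ are the imaginary and real parts of $m_y^{A-x}(J_x+i\psi)$. The first is non-negative by (c) for $A-x$. The second is non-negative by the Lee–Yang theorem, since $J_x\ge0$. The criterion follows from (3.1).

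(b) Let $s=\sup\{r\le1:r\psi\in\mathcal B(A-x)\}$. Let $U$ be a component of $A-x$, and choose $y\in U$ with $J_{xy}>0$. Lower all other couplings at $x$ to zero. By (a), and by (3.1) for $U$, we have for $r<s$
$$\frac\pi2>\alpha^A_x(r\psi)\ge r\psi_x+\arctan\big(\tanh J_{xy}\,\tan\alpha_y^U(r\psi)\big).$$
Hence $\alpha^U_y(r\psi)$ stays away from $\pi/2$ as $r\uparrow s$. By (b) for $U$, we have $s\psi\in\mathcal B(U-y)$. Continuity and (a) then give $s\psi\in\mathcal B(U)$.

This holds for every component, so $s\psi\in\mathcal B(A-x)$, and openness forces $s=1$. For the last assertion, enlarge $\psi$ slightly and consider the component of $x$.

(c) By (b), we can write $m_x^A(z)=\tanh(z_x+\lambda(z))$, where
$$\lambda(z)=\frac12\int_{-1}^1\sum_yJ_{xy}\,m_y^{A-x}(z+aJ_x)\,da.$$
By induction, $\operatorname{Im}\lambda(h+i\psi)\ge0$. Also $\psi_x+\operatorname{Im}\lambda(h+i\psi)<\pi/2$. Otherwise this quantity would equal $\pi/2$ at some $r\psi$, and adjusting $h_x$ would produce a zero of $Z_A$, contradicting the theorem for $A$. ∎

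### 3.2 An extremal counterexample

For $\delta>0$, let $\mathcal Z_\delta$ be the set of triples $(J,h,\varphi)$ on $\Lambda$ such that
$$Z_J(h+i\varphi)=0,\qquad |\varphi|+\delta'\mathbf 1\in\mathcal B_J\quad\text{for all }0\le\delta'<\delta.$$
Note that the couplings are allowed to vary. If the theorem fails, some $\mathcal Z_\delta$ is non-empty.

**Lemma 3.2.** *Each $\mathcal Z_\delta$ is compact.*

*Proof.* Take a sequence $(J^j,h^j,\varphi^j)$ in $\mathcal Z_\delta$. After extraction, all parameters converge in the extended reals, and $\varphi^j\to\varphi$ is finite. We may also assume that the Ising measures with parameters $(J^j,h^j)$ and $(J^j,0)$ converge, to $\nu$ and $\nu_0$. Write $\hat\nu(z)=\nu(e^{z\cdot\sigma})$, so that $\hat\nu(i\varphi)=0$.

Fix $0<\delta'<\delta$ and let $\psi=|\varphi|+\delta'\mathbf 1$. For $0\le\psi'\le\psi$, the functions $s\mapsto Z_{J^j}(is\psi')$ have only real zeros by Lee–Yang. For large $j$ they have none near $s=1$. Hurwitz's theorem gives
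$$\hat\nu_0(i\psi')\ne0\qquad(0\le\psi'\le\psi).\tag{3.2}$$
If $J^j$ and $h^j$ are bounded, the limit therefore belongs to $\mathcal Z_\delta$. Otherwise we show that $\hat\nu$ has no zero in the tube $\mathcal T=\{|\operatorname{Im}z|<\psi\}$, which is a contradiction.

Call an event $E$ *good* if $\nu(e^{z\cdot\sigma}\mathbf 1_E)$ is either identically zero or zero-free on $\mathcal T$. The events $\{\sigma_x=\pm1\}$ are good. Indeed, the conditioned measures are Ising models on $\Lambda-x$, so Lemma 3.1(b), the induction hypothesis and Hurwitz's theorem apply. This settles the case where $J^j$ is bounded and some $h^j_x$ diverges, since $\sigma_x$ is then $\nu$-almost surely constant.

Suppose now that $J^j_{xy}\to\infty$. The event $\{\sigma_x=\sigma_y\}$ is also good. Conditioning on it merges two vertices, and the merged zero-field models converge to $\nu_0$. By (3.2), they satisfy the hypothesis of the theorem for large $j$.

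By FKG, the probabilities of the four values of $(\sigma_x,\sigma_y)$ satisfy
$$p_{++}p_{--}\ge e^{4J^j_{xy}}p_{+-}p_{-+}.$$
We may thus assume $\nu(\sigma_x=-1,\sigma_y=1)=0$. Decompose accordingly $\hat\nu=\phi_{++}+\phi_{+-}+\phi_{--}$. Any two of the terms add up to the transform on a good event. If one term vanishes identically, we are done.

Otherwise, real shifts of $z_x$ and $z_y$ preserve $\mathcal T$ and multiply the ratio of any two terms by an arbitrary positive number. By Hurwitz's theorem each term is then zero-free, and no ratio is ever negative. The three continuous arguments vanish for real $z$, so they differ pairwise by less than $\pi$ throughout $\mathcal T$. The three terms thus lie in an open half-plane, and their sum is not zero. ∎

### 3.3 Proof of Theorem 2.3

Suppose the theorem fails. By Lemma 3.2, there is a largest $\delta$ with $\mathcal Z_\delta\ne\emptyset$. Choose $(J,h,\varphi)\in\mathcal Z_\delta$ minimising $\sum J_{xy}$.

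The couplings connect $\Lambda$, since otherwise a smaller model would have a forbidden zero. Also $\varphi\ne0$. After complex conjugation, we may choose $x,y$ with $\varphi_x>0$ and $J_{xy}>0$.

Let $\psi=|\varphi|+\delta\mathbf 1$. Lemma 3.1 and the maximality of $\delta$ give $\psi\in\mathcal B(\Lambda-x)$ and $\alpha^\Lambda_x(\psi)=\pi/2$. Define
$$m_\pm=m_y^{\Lambda-x}(h\pm J_x+i\varphi)=p_\pm+iq_\pm,\qquad m_0=m_y^{\Lambda-x}(J_x+i\psi)=p_0+iq_0.$$
By Lemma 3.1(c), $q_0>0$. For small $\zeta$, put
$$\ell_m(\zeta)=\operatorname{Im}\log(\cosh\zeta+m\sinh\zeta)=\operatorname{Im}\big(m\zeta+\tfrac12(1-m^2)\zeta^2\big)+O(|\zeta|^3).$$

Add small real numbers $a$ to $J_{xy}$ and $b$ to $h_y$, and add a small $\eta\ge0$ to both $\varphi_y$ and $\psi_y$. Recall that
$$Z_\Lambda(z)=\sum_\pm e^{\pm z_x}Z_{\Lambda-x}(z\pm J_x).$$
The zero therefore persists if we adjust $h_x$ and lower $\varphi_x$ by $\frac12\ell_{m_+}(b+a+i\eta)-\frac12\ell_{m_-}(b-a+i\eta)$. Lower $\psi_x$ by the same amount. We still have $\psi\ge|\varphi|+\delta\mathbf 1$, and now $\alpha_x^\Lambda(\psi)=\pi/2-\Delta$, where
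$$\Delta(a,b,\eta)=\tfrac12\ell_{m_+}(b+a+i\eta)-\tfrac12\ell_{m_-}(b-a+i\eta)-\ell_{m_0}(a+i\eta).$$
If $\Delta>0$, then $\psi\in\mathcal B(\Lambda)$ and $\delta$ is not maximal. Hence $\Delta\le0$ near the origin.

Set $p=(p_+-p_-)/2$. The first-order conditions are
$$q_+=q_-=q_0,\qquad p\le p_0.$$
Since $q_0>0$, the second-order condition at $\eta=0$ reads
$$(p-p_0)a^2+(p_++p_-)ab+p\,b^2\ge0\qquad(a,b\in\mathbb R).$$
It forces $p=p_0$, and then $p_++p_-=0$. Thus $m_+=m_0$ and $m_-=-\overline{m_0}$.

Consequently $\Delta(a,0,0)=0$ for all small $a$. Taking $a<0$ gives an element of $\mathcal Z_\delta$ with a smaller sum of couplings. This contradiction proves the theorem. ∎

### 3.4 Third cumulants

Let $G$ be the zero-field two-point matrix of a finite ferromagnet, and let $\Xi=\max_x\|G(x,\cdot)\|_4$. Denote by $\kappa_h$ the third joint cumulant in the field $h$.

**Corollary 3.3.** *For all $h,k\in\mathbb R^\Lambda$ and $x,y\in\Lambda$,*
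$$|\kappa_h(\sigma_x,\sigma_y,\sigma(k))|\le C(\Xi)\,G(x,y)\log\frac e{G(x,y)}\;\big\|G|k|\big\|_4.$$

*Proof.* Let $\psi\ge0$. By Lee–Yang and Hadamard factorisation [N1],
$$Z(\zeta\psi)/Z(0)=\prod_j(1+\zeta^2/a_j^2),\qquad a_j>0.$$
The zero-field fourth cumulant of $\sigma(\psi)$ is thus $-12\sum_ja_j^{-4}$. Aizenman's tree bound [A] says that its absolute value is at most $2\|G\psi\|_4^4$. Hence $\|G\psi\|_4\le3/2$ implies that all $a_j>1$. The condition is preserved when $\psi$ decreases, so Theorem 2.3 gives
$$Z(z)\ne0\quad\text{whenever}\quad\big\|G|\operatorname{Im}z|\big\|_4\le3/2.\tag{3.3}$$

Normalise $\|G|k|\|_4=1$ and let $\eta=1/(4\Xi)$. Take $z=h+\zeta k+\zeta'e_y$ with $|\operatorname{Im}\zeta|\le1$ and $|\zeta'|\le\eta$. By (3.3), $\cosh\zeta''+m_x(z)\sinh\zeta''\ne0$ for $|\zeta''|\le\eta$. Therefore $|m_x(z)|\le\coth\eta$.

By Cauchy's estimate in $\zeta'$, the function $\phi(\zeta)=\partial_x\partial_y\log Z(h+\zeta k)$ is bounded by $C_0=\eta^{-1}\coth\eta$ on the strip $|\operatorname{Im}\zeta|\le1$. On the real axis it is bounded by $G(x,y)$, by (2.5). The three-lines theorem gives
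$$|\phi(\zeta)|\le G(x,y)^{1-|\operatorname{Im}\zeta|}\,C_0^{|\operatorname{Im}\zeta|}.$$
Estimate $\phi'(0)$ on the circle of radius $1/\log(eC_0/G(x,y))$ to conclude. ∎

## 4 Localisation estimates

Fix $\beta<\beta_c$, put $\varepsilon=\beta_c-\beta$, and work on a torus of side $L\ge\max(3,\varepsilon^{-1/2})$. Let $\mu=\mu_{\beta,h}$ be the Ising measure there, in an arbitrary real field $h$. Set
$$\mathcal D(F)=\sum_x\mu\big((\nabla_xF)^2\big).$$
For a random vector or scalar $V$, write $\|V\|=\mathbb E[\|V\|_2^2]^{1/2}$.

Let $K$ be the adjacency matrix plus $2d$ times the identity, so that $0\le K\le4d$ as a quadratic form. Sample $\sigma$ from $\mu$ and observe
$$Y_t=tK^{1/2}\sigma+B_t,\qquad0\le t\le\beta,$$
where $B$ is an independent Brownian motion. Given the observation up to time $t$, the law $\langle\cdot\rangle_t$ of $\sigma$ is $\mu_{\beta-t,\,h+K^{1/2}Y_t}$. At $t=\beta$ it is a product measure.

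Let $\Sigma_t$ be the covariance matrix of this law and $\kappa_t$ its third cumulant. For a function $F$, let $v_t=\operatorname{Cov}_t(F,\sigma)$. The filtering equations, with $W$ the innovation Brownian motion, are
$$d\langle F\rangle_t=v_t\cdot K^{1/2}dW_t,\qquad dv_t=-\Sigma_tKv_t\,dt+\sum_z\kappa_t(F,\sigma,\sigma_z)(K^{1/2}dW_t)_z.\tag{4.1}$$

Write $r=\varepsilon+t$. By Section 2.4, the zero-field torus two-point function at inverse temperature $\beta-t$ is at most
$$g_r(x)=C(1+|x|)^{2-d}e^{-c\sqrt r|x|}.$$
Set $\tilde g_r(x)=\log(e+|x|)(1+|x|)^{2-d}e^{-c\sqrt r|x|/2}$. Since $d\ge5$,
$$\|g_r\|_1\le\frac Cr,\qquad\|g_r\|_2\le C,\qquad\|g_r\|_{4/3}\le Cr^{-3/8},\qquad\|\tilde g_r\|_1\le\frac Cr\log\frac er.$$
By Young's inequality, $\|g_r*|k|\|_4\le Cr^{-3/8}\|k\|_2$. Hence (2.5) and Corollary 3.3 give the deterministic bounds
$$\|\Sigma_t\|_{\rm op}\le\frac Cr,\qquad\Big(\sum_z\kappa_t(\sigma_x,\sigma_y,\sigma_z)^2\Big)^{1/2}\le Cr^{-3/8}\,\tilde g_r(x-y).\tag{4.2}$$

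Given a vector $f$, define the linearised flow by
$$\dot f_t=K\Sigma_tf_t,\qquad f_0=f,\qquad w_t=\Sigma_tf_t.$$
By (4.1), both $f_t\cdot v_t$ and $w_t$ are martingales. In particular,
$$\operatorname{Cov}_\mu(F,\sigma(f))=\mathbb E[f_t\cdot v_t].\tag{4.3}$$
Finally, set
$$\mathfrak b(f)=\int_0^\beta r^{-3/4}\big\|\tilde g_r*|f|\big\|_2^2\,dt\le C\varepsilon^{-9/5}\|f\|_2^2.\tag{4.4}$$

**Lemma 4.1.** *Uniformly in $h$ and $t\in(0,\beta]$,*
$$\|w_t-w_0\|^2+t^{-2}\|f_t-f-tKw_0\|^2\le C\big(\mathfrak b(f)+t^{1/5}\|w_0\|_2^2\big).$$

*Proof.* Let $a(t)=\|w_t-w_0\|^2$, which is non-decreasing. Since $f_t-f=\int_0^tKw_s\,ds$, the second term on the left is at most $Ca(t)$. For the same reason,
$$\|f_t-f\|^2\le Ct^2\big(\|w_0\|_2^2+a(t)\big).$$
Itô's isometry and (4.2) give
$$a'(t)\le Cr^{-3/4}\big\|\tilde g_r*|f_t|\big\|^2\le Cr^{-3/4}\big\|\tilde g_r*|f|\big\|_2^2+Cr^{-3/4}\log^2(e/r)\big(\|w_0\|_2^2+a(t)\big).$$
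The last coefficient is at most $Ct^{-4/5}$, which is integrable. Gronwall's inequality concludes the proof. ∎

**Proposition 4.2.** *For every $F$ and $t\in[0,\beta]$,*
$$\|v_t\|^2\le Cr^{-2}\mathcal D(F),\qquad\mathbb E[\operatorname{Var}_t(F)]\le Cr^{-1}\mathcal D(F).$$

*Proof.* At the final time the measure is a product, so $v_\beta=\Sigma_\beta\langle\nabla F\rangle_\beta$. By (4.3), (4.4) and Lemma 4.1,
$$|f\cdot v_0|=\big|\mathbb E[w_\beta\cdot\langle\nabla F\rangle_\beta]\big|\le C\varepsilon^{-1}\|f\|_2\,\mathcal D(F)^{1/2}.$$
This proves the first bound at $t=0$, for every field. Apply it to the conditional measure at time $t$ and average to obtain the first bound in general.

For the second bound, (4.1) gives
$$\mathbb E[\operatorname{Var}_t(F)]=\int_t^\beta\|K^{1/2}v_s\|^2ds+\mathbb E[\operatorname{Var}_\beta(F)].$$
The last term is at most $\mathcal D(F)$ by the Poincaré inequality for product measures. ∎

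From now on $h=0$. Since $\mathcal E\ge c\,\mathcal D$, Proposition 4.2 holds with $\mathcal E$ in place of $\mathcal D$. In particular, the spectral gap is at least $c\varepsilon$.

## 5 Replacement of the drift

Throughout this section, $\beta_n<\beta_c$ tends to $\beta_c$, and we work on tori of side $L_n\ge\varepsilon_n^{-1/2}$. Write $G$ and $S$ for the torus two-point operator and its symbol. For fixed $\beta<\beta_c$, the torus two-point function converges in $\ell^1$ as $L\to\infty$. We take $L_n$ so large that $|S-S_{\beta_n}|\le1/n$.

### 5.1 The kinetic coefficient

Let $(e_p)$ be the orthonormal basis of plane waves, and $\hat u(p)$ the coefficients of $u$ in this basis. Let $\rho_p$ be the spectral measure of $-\mathcal L$ at $\sigma(e_p)$. It has mass $S(p)$. Define
$$\nu_p(d\lambda)=\lambda\rho_p(d\lambda),\qquad R_p(s)=\int e^{-\lambda s}\nu_p(d\lambda)=\sum_ze^{ip\cdot z}\mathcal E(\sigma_0,P_s\sigma_z).$$
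The masses $R_p(0)$ are uniformly bounded. By translation invariance, the $\sigma(e_p)$ generate mutually orthogonal $\mathcal L$-invariant subspaces.

**Lemma 5.1.** *As $n\to\infty$ and $p\to0$, $\nu_p$ converges weakly to a finite measure $\nu$ with Laplace transform $R$. Moreover, $\Gamma=\nu(\{0\})>0$.*

*Proof.* Uniqueness of the critical Gibbs measure, continuity of the rates and (2.7) give $R_p(s)\to R(s)$ for all $s\ge0$. The function $R$ is continuous at $0$. This proves weak convergence, and $\Gamma=\nu(\{0\})$ follows.

The measure $\rho_0$ is supported in $[c\varepsilon,\infty)$, has mass at least $c/\varepsilon$, and gives mass at most $C/\delta$ to $(\delta,\infty)$. Hence
$$\nu_0([0,\delta])\ge c\varepsilon\,(c/\varepsilon-C/\delta).$$
Let $n\to\infty$ and then $\delta\to0$ to obtain $\Gamma\ge c^2$. ∎

### 5.2 The replacement estimate

Call a sequence of real vectors $f=f^n$ *admissible* if, with $u=Gf$,
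$$\|f\|_2\to0,\qquad\mathfrak b(f)\to0,\qquad\sup_n\|u\|_2<\infty.$$
By the infrared bound in (2.4), the measure $|\hat u(p)|^2$ then concentrates at $p=0$.

**Proposition 5.2.** *For an admissible sequence,*
$$\lim_{s\to\infty}\limsup_{n\to\infty}\ \sup_{\mathcal E(F)\le1}\big|\mathcal E(F,P_s\sigma(u))-\Gamma\,\mu(F\sigma(f))\big|=0.$$

*Proof.* Fix $F$ with $\mathcal E(F)\le1$. Write $\Phi_s=P_s\sigma(u)$, and localise up to time $t=1/s$, for $s$ large. Proposition 4.2 gives
$$\|v_t\|\le C/t,\qquad\|F-\langle F\rangle_t\|\le Ct^{-1/2}.$$

**Step 1: fluxes.** Decompose $\partial_{x,A}F$ into successive single-spin flips, and change variables in each term. This gives, for all $F$ and $\Phi$,
$$\mathcal E(F,\Phi)=\sum_y\mu\big(j_y(\Phi)\nabla_yF\big),\qquad\|j(\Phi)\|^2\le C\,\mathcal E(\Phi).\tag{5.1}$$
Here $j_y(\Phi)$ is a finite sum of terms $c_A(\tau_x\sigma)\partial_{x,A}\Phi$ with $x$ near $y$, evaluated at locally modified configurations and multiplied by bounded local functions. The map $j$ is linear. Taking $F=\sigma_y$ shows that $\mu(j_y(\Phi))=\mathcal E(\sigma_y,\Phi)$. Put $j^s=j(\Phi_s)$, so that $\|j^s\|\le C$.

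**Step 2: smoothing the test function.** Let $\tilde F(\sigma)=\mathbb E[\langle F\rangle_t\mid\sigma]$. Then
$$\mathcal E(F,\Phi_s)=-\mathbb E\big[(F-\langle F\rangle_t)\mathcal L\Phi_s\big]+\mathcal E(\tilde F,\Phi_s).$$
The first term is $O(t^{-1/2}\|\mathcal L\Phi_s\|)$.

Conditionally on $\sigma$, the field is $tK\sigma+K^{1/2}B_t$. This formula extends $\tilde F$ to real-valued $\sigma$, with
$$\partial_{\sigma_y}\tilde F=t\,\mathbb E[(Kv_t)_y\mid\sigma].$$
Changing $\sigma_y$ by $a\in[-2,2]$ amounts to shifting $B_t$ by $taK^{1/2}e_y$. The corresponding Gaussian density $\zeta$ satisfies $\mathbb E(\zeta-1)^2=e^{2da^2t}-1\le Ct$. Integrating over $\sigma_y\in[-1,1]$, we obtain
$$\big|\nabla_y\tilde F-t\,\mathbb E[(Kv_t)_y\mid\sigma]\big|\le Ct^{3/2}\,\mathbb E[(Kv_t)_y^2\mid\sigma]^{1/2}.$$
Since $v_t$ depends only on the observation, (5.1) yields
$$\mathcal E(\tilde F,\Phi_s)=t\,\mathbb E[\langle j^s\rangle_t\cdot Kv_t]+O(t^{1/2}).$$
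Compare with (4.3). The quantity to be estimated is at most
$$C\Big(t^{-1/2}\|\mathcal L\Phi_s\|+t^{1/2}+t^{-1}\|f_t-tKu\|+\|\langle j^s\rangle_t-\Gamma u\|\Big).\tag{5.2}$$

**Step 3: the error terms.** By Lemma 5.1,
$$\limsup_n\,t^{-1}\|\mathcal L\Phi_s\|^2\le C\int s\lambda e^{-2\lambda s}\,\nu(d\lambda),$$
which tends to zero as $s\to\infty$ by dominated convergence. Since $w_0=u$, Lemma 4.1 and admissibility give
$$\limsup_n\,t^{-1}\|f_t-tKu\|\le Ct^{1/10}.$$

For the last term in (5.2), fix $s_0\le s$. By (5.1) and Lemma 5.1,
$$\limsup_n\|j^s-j^{s_0}\|^2\le C\int(e^{-\lambda s}-e^{-\lambda s_0})^2\,d\nu\le C\big(R(2s_0)-\Gamma\big).$$
The vector $\mu(j^{s_0})$ has Fourier coefficients $R_p(s_0)\hat u(p)$. Hence
$$\limsup_n\|\mu(j^{s_0})-\Gamma u\|_2\le C\big(R(s_0)-\Gamma\big).$$

It remains to bound the fluctuations of $\langle j^{s_0}\rangle_t$. For any function $\psi$, (4.1), (2.6) and $\|g_r\|_2\le C$ imply
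$$\|\langle\psi\rangle_t-\mu(\psi)\|\le Ct^{1/2}\sum_x\|\nabla_x\psi\|_\infty.$$
Write $j^{s_0}_y=\sum_zu(y+z)\,j_y(P_{s_0}\sigma_{y+z})$ and apply this bound to each term. By (2.7),
$$\sum_x\|\nabla_xj_y(P_{s_0}\sigma_{y+z})\|_\infty\le C_{s_0}e^{-c|z|}.$$
Minkowski's inequality therefore gives $\|\langle j^{s_0}\rangle_t-\mu(j^{s_0})\|\le C_{s_0}t^{1/2}$.

Letting $n\to\infty$, then $s\to\infty$, then $s_0\to\infty$ shows that (5.2) vanishes. ∎

### 5.3 A single relaxation rate

Let $\pi_p$ be the law of $x=\lambda S(p)$ when $\lambda$ has law $\rho_p/S(p)$. Its mean is $R_p(0)\le C$.

**Corollary 5.3.** *For an admissible sequence,*
$$\sum_p|\hat u(p)|^2\int\min(1,|x-\Gamma|)\,\pi_p(dx)\longrightarrow0.$$

*Proof.* By the spectral theorem, the square of the supremum in Proposition 5.2 is $\sum_p|\hat u(p)|^2\mathfrak e_s(p)$, where
$$\mathfrak e_s(p)=\int\frac{(xe^{-sx/S(p)}-\Gamma)^2}{x}\,\pi_p(dx).$$
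Splitting at $x=M$ gives
$$\int\min(1,|x-\Gamma|)\,d\pi_p\le\frac CM+\big(M\mathfrak e_s(p)\big)^{1/2}+\frac{M^2s}{S(p)}.$$
Moreover, $\sum_p|\hat u(p)|^2/S(p)\le\|u\|_2\|f\|_2\to0$. Sum against $|\hat u(p)|^2$, and let $n$, $s$ and $M$ tend to infinity in this order. ∎

## 6 Proof of Theorems 2.1 and 2.2

### 6.1 The magnetisation

By (2.4) and (4.4), the sequence $f=e_0/S(0)$ is admissible, and $u=e_0$. Corollary 5.3 gives $\pi_0\Rightarrow\delta_\Gamma$. The normalised torus autocorrelation at time $S(0)t$ is $\int e^{-xt}\pi_0(dx)$, so it converges to $e^{-\Gamma t}$.

At fixed $\beta<\beta_c$, the torus autocorrelation $S(0)-\int_0^tR_0(s)\,ds$ converges to $C_\beta(t)$ as $L\to\infty$. Since $L_n$ may be taken arbitrarily large, the first assertion of Theorem 2.2 follows. The spectral gap gives $C_\beta(\chi t)\le\chi e^{-ct}$, so the second follows by dominated convergence. ∎

### 6.2 The spin field

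For fixed $n$, the law of the process on $\mathbb Z^d$ is a limit of laws on subcritical tori. Indeed, first let $L\to\infty$ and then, if $\beta_n=\beta_c$, let $\beta\uparrow\beta_c$. By a diagonal argument, it suffices to work in the setting of Section 5, with $L_n$ as large as we wish.

In particular, sums over $p$ can be replaced by integrals in $k=np$. Proposition A.1 gives
$$n^{-2}S(k/n)\longrightarrow(\theta+D|k|^2)^{-1}\quad\text{in }L^2_{\rm loc}.\tag{6.1}$$
Large $k$ are controlled by the infrared bound and the smoothness of the test functions.

**Step 1: concentration of the spectral measures.** Fix a non-zero $H\in C_c^\infty$ and let $f=n^{-(d+4)/2}H(\cdot/n)$. Then $\|f\|_2\asymp n^{-2}$. Split the kernel $\tilde g_r$ at $|x|=n$, using its $\ell^1$ norm inside and its $\ell^2$ norm outside. Together with the bound on $\|\tilde g_r\|_1$, this gives
$$\big\|\tilde g_r*|f|\big\|_2\le C(H)\log n\,\min\big(1,(rn^2)^{-1}\big).$$
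Thus $\mathfrak b(f)\le C(H)n^{-1/2}\log^2n$.

By (6.1), the measure $|\hat u|^2$ has, in the variable $k$, a limiting integrable density proportional to $|\hat H(k)|^2(\theta+D|k|^2)^{-2}$. Hence $f$ is admissible. The density is positive almost everywhere, because $\hat H$ is analytic. Corollary 5.3 therefore implies
$$\pi_{k/n}\Rightarrow\delta_\Gamma\quad\text{locally in measure in }k.\tag{6.2}$$

**Step 2: martingale approximation.** Extend the stationary process to all real times. For a deterministic family $(\Phi_r)_{r\in\mathbb R}$ of functions, let $\mathcal M(\Phi)$ be the integral of $\partial_{x,A}\Phi_r$ against the compensated jump measure of the process. Then
$$\mathbb E[\mathcal M(\Phi)^2]=2\int\mathcal E(\Phi_r)\,dr.$$
By Dynkin's formula and ergodicity on the torus, the value of $\sigma(w)$ at time $t$ is $\mathcal M(\mathbf 1_{r<t}P_{t-r}\sigma(w))$.

Replace $P_{t-r}\sigma(w)$ by $P_s\sigma(e^{-\Gamma(t-r)G^{-1}}w)$. By the spectral theorem, the mean square error equals
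$$\sum_p|\hat w(p)|^2S(p)\left[1-4\int\frac{xe^{-sx/S(p)}}{x+\Gamma}\,\pi_p(dx)+\frac{R_p(2s)}\Gamma\right].\tag{6.3}$$
Take $w=n^{-(d+2)/2}H(\cdot/n)$. The bracket is bounded, and by (6.2) it converges in measure to $R(2s)/\Gamma-1$. By (6.1), the error (6.3) therefore vanishes as $n\to\infty$ and then $s\to\infty$.

**Step 3: Gaussian limit.** Consider a finite sum $\sum_jX^n_{t_j}(H_j)$ with $t_j\ge0$. Let $w^j=n^{-(d+2)/2}H_j(\cdot/n)$. By Step 2, we may replace the sum by $\mathcal M(P_s\sigma(w_r))$, where
$$w_r=\sum_j\mathbf 1_{r<n^2t_j}\,e^{-\Gamma(n^2t_j-r)G^{-1}}w^j.$$
The variance of this integral is $2\int\sum_p|\hat w_r(p)|^2R_p(2s)\,dr$. It converges to $R(2s)/\Gamma$ times the variance prescribed by (2.3). The same formula shows that the times $r<-Mn^2$ contribute negligibly as $M\to\infty$, so we discard them.

Fourier bounds give $\|w_r\|_2\le C/n$ and $\|w_r\|_\infty\le Cn^{-(d+2)/2}$. By (2.7), the jumps of the martingale thus tend to zero uniformly. Its predictable bracket has density
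$$Q_r=\sum_{x,A}c_A(\tau_x\sigma)\big(\partial_{x,A}P_s\sigma(w_r)\big)^2.$$
Again by (2.7),
$$\|\nabla_yQ_r\|_\infty\le C_s\sum_ze^{-c|y-z|}w_r(z)^2.$$
Then (2.6), Young's inequality and $\|g_\varepsilon\|_2\le C$ give
$$\operatorname{Var}_\mu(Q_r)\le C_s\|w_r\|_2^3\|w_r\|_\infty=o(n^{-4}).$$
The time interval has length $O(n^2)$, so the bracket is asymptotically deterministic. The martingale central limit theorem [JS, Chapter VIII] applies. Letting $s\to\infty$ proves convergence of the finite-dimensional distributions.

**Step 4: tightness.** Let $M^n$ and $\hat M^n$ be the Dynkin martingales of $X^n(H)$ for the process and for its time reversal on $[0,T]$. By reversibility, up to the convention at jump times,
$$2\big(X^n_t(H)-X^n_0(H)\big)=M^n_t-\big(\hat M^n_T-\hat M^n_{T-t}\big).$$
Both martingales have uniformly vanishing jumps, and their brackets grow at rate at most $Cn^{-d}\sum_xH(x/n)^2\le C(H)$. They are therefore tight with continuous limits, and so is $X^n(H)$. This proves Theorem 2.1. ∎

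## Appendix A. The static two-point function

**Proposition A.1.** *There is $D>0$ such that, if $\beta_n<\beta_c$ and $n^2/\chi(\beta_n)\to\theta\in[0,\infty)$, then*
$$n^{-2}S_{\beta_n}(k/n)\longrightarrow(\theta+D|k|^2)^{-1}\quad\text{in }L^2_{\rm loc}(\mathbb R^d).$$

*Proof.* **Step 1: expansion at fixed $\beta$.** Let $\eta=1/21$ and $t=\varepsilon^{1-\eta}$, with $\varepsilon$ small. On a large torus, let $\bar\Sigma(p)$ be the symbol of $\mathbb E[\Sigma_t]$.

Apply Lemma 4.1 to $f=e_p$, taking real and imaginary parts. By (4.4),
$$\|f_t-f-tKGf\|\le Ct^{11/10}/\varepsilon.$$
Since $Gf=\mathbb E[\Sigma_tf_t]$ and $\|\Sigma_t\|_{\rm op}\le C/t$,
$$S(p)=\bar\Sigma(p)\big(1+t\hat K(p)S(p)\big)+O(t^{1/10}/\varepsilon).\tag{A.1}$$
At $p=0$ this gives $\bar\Sigma(0)\asymp1/t$.

The kernel of $\mathbb E[\Sigma_t]$ is lattice-symmetric and lies between $0$ and $g_t$. Also $\sum_x|x|^jg_t(x)\le Ct^{-1-j/2}$ for $j=2,4$. For $|p|^2\le ct$, Taylor's formula thus gives $\bar\Sigma(p)\asymp1/t$ and
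$$\Psi(p):=\frac1{\bar\Sigma(p)}-t\hat K(p)=\Psi(0)+D_\beta|p|^2+O(|p|^4/t),\qquad|D_\beta|\le C.$$
By (A.1), $S(p)\Psi(p)=1+O(\varepsilon^\eta)$.

Let $L\to\infty$ along a subsequence on which $D_\beta$ converges. The infrared bound at $|p|^2=M\varepsilon$, with $M$ a large constant, shows that $D_\beta\ge c$. We conclude that
$$S_\beta(p)=\frac{1+O(\varepsilon^{\eta/2})}{\chi(\beta)^{-1}+D_\beta|p|^2}\qquad\text{for }|p|^2\le\varepsilon^{1-\eta/2}.\tag{A.2}$$

**Step 2: convergence of $D_\beta$.** The Lebowitz inequality gives $\partial_\beta G_\beta(x)\le\sum_{y\sim z}G_\beta(y)G_\beta(x-z)$. By (2.4),
$$0\le G_{\beta'}(x)-G_\beta(x)\le C\varepsilon(1+|x|)^{4-d}\qquad(\beta\le\beta'<\beta_c).\tag{A.3}$$
Fix a non-zero $\phi\in C_c^\infty$ with $\phi\ge0$, and let $\ell^2=\varepsilon^{-1+\eta/4}$. Suppose $\beta_c-\beta'\in[\varepsilon/2,\varepsilon]$. Fourier inversion, (A.2) and the local integrability of $|k|^{-4}$ give
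$$\ell^{-2}\sum_x\phi(x/\ell)G_{\beta'}(x)=\frac{c_\phi}{D_{\beta'}}+O(\varepsilon^{\eta/4}),\qquad c_\phi=\int\frac{\hat\phi(k)}{|k|^2}\frac{dk}{(2\pi)^d}>0.$$
Frequencies outside the range of (A.2) are negligible by the rapid decay of $\hat\phi$.

By (A.3), the left side changes by at most $C\varepsilon\ell^2=C\varepsilon^{\eta/4}$ between $\beta$ and $\beta'$. Hence $|D_\beta-D_{\beta'}|\le C\varepsilon^{\eta/4}$. Summing over dyadic values of $\varepsilon$ shows that $D_\beta\to D>0$. With (A.2), this proves the proposition for $\theta>0$.

**Step 3: the case $\theta=0$.** Choose $\beta_n'$ with $n^2/\chi(\beta_n')=\theta'$, for a small $\theta'>0$. For large $n$, $\beta'_n\le\beta_n$. Split $G_{\beta_n}-G_{\beta'_n}$ at $|x|=n\theta'^{-1/8}$.

By (A.3), the inner part has $\ell^1$ norm at most $Cn^2\theta'^{1/2}$. By (2.4), the outer part has squared $\ell^2$ norm at most $Cn^{4-d}\theta'^{(d-4)/8}$. By Plancherel's identity, $n^{-2}(S_{\beta_n}-S_{\beta_n'})(k/n)$ tends to zero in $L^2_{\rm loc}$ as $n\to\infty$ and then $\theta'\to0$. The result follows from the case $\theta'>0$. ∎

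## References

[A] M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, *Comm. Math. Phys.* 86 (1982).

[ADS] M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, *Comm. Math. Phys.* 334 (2015).

[BD] R. Bauerschmidt, B. Dagallier, Log-Sobolev inequality for near critical Ising models, arXiv:2202.02301.

[CE] Y. Chen, R. Eldan, Localization schemes: a framework for proving mixing bounds for Markov chains, *FOCS* (2022).

[CJN] F. Camia, J. Jiang, C. M. Newman, Monotonicity of Ursell functions in the Ising model, *Comm. Math. Phys.* 401 (2023).

[CLT] L. Cardoso, C. Landim, K. Tsunoda, Critical stationary fluctuations in reaction–diffusion processes, arXiv:2603.09039.

[Da] D. A. Dawson, Critical dynamics and fluctuations for a mean-field model of cooperative behavior, *J. Stat. Phys.* 31 (1983).

[DL] B. Dagallier, C. Landim, Critical dynamical fluctuations in reaction-diffusion processes, arXiv preprint (2025).

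[DP] H. Duminil-Copin, R. Panis, New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions, arXiv:2404.05700.

[DSS] J. Ding, J. Song, R. Sun, A new correlation inequality for Ising models with external fields, *Probab. Theory Related Fields* 186 (2023).

[E] R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, *Geom. Funct. Anal.* 23 (2013).

[F] J. Fröhlich, On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\ge4$ dimensions, *Nuclear Phys. B* 200 (1982).

[FSS] J. Fröhlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, *Comm. Math. Phys.* 50 (1976).

[GMW] P. Grazieschi, K. Matetski, H. Weber, The dynamical Ising–Kac model in 3D converges to $\Phi^4_3$, *Probab. Theory Related Fields* (2025).

[HH] P. C. Hohenberg, B. I. Halperin, Theory of dynamic critical phenomena, *Rev. Mod. Phys.* 49 (1977).

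[Hu] H. Hu, Polynomial rate of relaxation for the Glauber dynamics of infinite-volume critical Ising model, arXiv:2410.23974.

[JS] J. Jacod, A. N. Shiryaev, *Limit Theorems for Stochastic Processes*, Springer (2003).

[KL] C. Kipnis, C. Landim, *Scaling Limits of Interacting Particle Systems*, Springer (1999).

[KM] Y.-H. Kim, E. Milman, A generalization of Caffarelli's contraction theorem via (reverse) heat flow, *Math. Ann.* 354 (2012).

[L] T. M. Liggett, *Interacting Particle Systems*, Springer (1985).

[LPS] Y. Liu, R. Panis, G. Slade, The torus plateau for the high-dimensional Ising model, arXiv:2405.17353.

[LS] E. Lubetzky, A. Sly, Critical Ising on the square lattice mixes in polynomial time, *Comm. Math. Phys.* 313 (2012).

[LY] T. D. Lee, C. N. Yang, Statistical theory of equations of state and phase transitions II, *Phys. Rev.* 87 (1952).

[MS] D. Mikulincer, Y. Shenfeld, The Brownian transport map, *Probab. Theory Related Fields* 190 (2024).

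[MW] J.-C. Mourrat, H. Weber, Convergence of the two-dimensional dynamic Ising–Kac model to $\Phi^4_2$, *Comm. Pure Appl. Math.* 70 (2017).

[N1] C. M. Newman, Inequalities for Ising models and field theories which obey the Lee–Yang theorem, *Comm. Math. Phys.* 41 (1975).

[N2] C. M. Newman, Normal fluctuations and the FKG inequalities, *Comm. Math. Phys.* 74 (1980).

[S] A. Sakai, Lace expansion for the Ising model, *Comm. Math. Phys.* 272 (2007); Correct bounds on the Ising lace-expansion coefficients, *Comm. Math. Phys.* 392 (2022).
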